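\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\acr}{\alpha_{\mathrm{cr}}}
\newcommand{\inn}[2]{\langle #1,#2\rangle}

\title{Sobolev improving for averages over osculating planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to endpoints, the $L^p$-Sobolev regularity of the $k$-plane transform in $\R^n$ restricted to the translates of the osculating $k$-planes of a non-degenerate curve, for all $1\le k<n$ and all $1<p<\infty$. The case of lines is a theorem of Ko, Lee and Oh. For $k\ge2$ one has to exploit cancellation at angular scales finer than those of the usual cone decoupling inequalities, and for $k>2n/3$ new obstructions appear. The proof combines a high-low decomposition of a square function with a weighted decoupling inequality for nested cones.
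\end{abstract}

\maketitle

\section{Introduction}

Fix integers $1\le k<n$ and write $m:=n-k$. Let $\gamma\colon[0,1]\to\R^n$ be a smooth curve which is \emph{non-degenerate}, in the sense that $\gamma'(s),\dots,\gamma^{(n)}(s)$ are linearly independent for every $s$. Its \emph{osculating $k$-plane} at $s$ is $V(s):=\mathrm{span}\{\gamma'(s),\dots,\gamma^{(k)}(s)\}$. Given a real-valued $\chi\in C^\infty_c(\R^k\times(0,1))$, define
\begin{equation}\label{operator}
\cR f(x,s):=\int_{\R^k}f\Big(x+\sum_{i=1}^ku_i\gamma^{(i)}(s)\Big)\chi(u,s)\,\ud u,\qquad (x,s)\in\R^n\times\R .
\end{equation}
This is a local version of the $k$-plane transform, restricted to the planes $x+V(s)$.

Our aim is to find the number of derivatives that $\cR$ gains on $L^p$. Put $K_i:=i(i+1)/2$ and
\begin{equation}\label{critical}
\acr(p):=\min\Big\{\frac1{2m},\ \frac{k}{p'},\ \min_{0\le i<k}\frac1{m+i}\Big(\frac1p+\frac{K_i}{p'}\Big)\Big\}.
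\end{equation}

\begin{theorem}\label{main theorem}
If $\gamma$ is non-degenerate, $1<p<\infty$ and $\alpha<\acr(p)$, then
\begin{equation}\label{main ineq}
\|\cR f\|_{L^p_\alpha(\R^{n+1})}\lesssim\|f\|_{L^p(\R^n)}.
\end{equation}
\end{theorem}

No larger exponent is possible, whatever the values of $k$, $n$ and $p$.

\begin{proposition}\label{necessity}
Suppose $\chi\ge0$ does not vanish identically. If \eqref{main ineq} holds, then $\alpha\le\acr(p)$.
\end{proposition}

We do not address the endpoint $\alpha=\acr(p)$. For $k\le 2n/3$ the terms with $i\ge1$ in \eqref{critical} are redundant and
\[
\acr(p)=\begin{cases}\frac1{mp}&\text{if }p'\le2,\\[2pt] \frac1{2m}&\text{if }2\le p'\le2km,\\[2pt] \frac k{p'}&\text{if }p'\ge 2km.\end{cases}
\]
For $k>2n/3$ the graph of $\acr$ has further corners. In all cases, $\acr(p)=k/p'$ if and only if
\[
p'\ge q_{\mathrm{cr}}:=\max\{2km,\ km+K_{k-1}+1\}.
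\]

When $k=1$, the operator \eqref{operator} is a restricted X-ray transform. The microlocal study of such transforms goes back to Greenleaf--Uhlmann \cite{GU} and Greenleaf--Seeger \cite{GS}. For $n=3$, Pramanik and Seeger \cite{PS06} derived sharp $L^p$-Sobolev bounds from Wolff's decoupling inequality \cite{Wolff}, whose optimal form is due to Bourgain and Demeter \cite{BD}. Ko, Lee and Oh \cite{KLOxray} then settled the case $k=1$ in every dimension. For $(k,n)=(2,3)$, Theorem~\ref{main theorem} follows from the small cap decoupling inequality for the light cone of Maldague and Guth \cite{MG}, which builds on work of Guth, Wang and Zhang \cite{GWZ}. For $k=n-1$ the adjoint of $\cR$ averages over an $n$-parameter family of plane curves, and related smoothing estimates appear in \cite{CGY}. As far as we are aware, the sharp range was not known for any $2\le k\le n-2$.

The new difficulty for $k\ge2$ is one of scale. At frequency $\lambda$, the annihilators $V(s)^\perp$ of nearby planes typically separate at the angular scale $\lambda^{-1}$, whereas the natural decoupling for the cone which they sweep out stops at $\lambda^{-1/k}$. This is a \emph{small cap} problem in the sense of Demeter, Guth and Wang \cite{DGW}; see \cite{JO} for recent estimates of this kind for moment curves. Iterating decoupling inequalities of decreasing degree is in general wasteful. For $(k,n)=(2,3)$ and $p'=4$, it gives $3/8$ of a derivative rather than $1/2$.

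We instead pass to a square function, using the theorem of Guth and Maldague for the moment curve \cite{GM}, and refine the square function one scale at a time, as in the high-low method of \cite{GWZ,GMW,GM}. Each refinement produces cross terms. Their frequencies lie near a nested family of cones, whose degrees depend on the scale. To decouple with respect to these cones, we sort frequencies by the sizes of the $\inn{\gamma^{(i)}(s)}{\xi}$ and approximate the cones by cylinders over moment curves. This device originates in \cite{PS07}, and was developed for nested cones by Beltran, Guo, Hickman and Seeger \cite{BGHS} and by Ko, Lee and Oh \cite{KLO}. We use it in a weighted form, akin to refined decoupling \cite{GIOW}, which takes advantage of the positivity of the square function. The exponents produced by the different scales are then summed by solving an elementary optimisation problem, whose value is \eqref{critical}.

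\subsection{Corollaries} The proof gives the frequency localised bound
\begin{equation}\label{dyadic}
\|\cR P_\lambda f\|_{L^p(\R^{n+1})}\lesssim_\varepsilon\lambda^{-\acr(p)+\varepsilon}\|f\|_{L^p(\R^n)},\qquad\lambda\ge1,
\end{equation}
where $P_\lambda$ is a smooth projection to the frequencies $|\xi|\sim\lambda$. We record two applications.\medskip

\noindent\emph{Averages over jets of polynomials.} Identify $\R^n$ with the space of real polynomials $P$ of degree less than $n$. For $\chi_0\in C^\infty_c((0,1))$ and a function $g$ on $\R^{m+1}$, let
\[
\mathcal Ag(P):=\int g\big(s,P(s),P'(s),\dots,P^{(m-1)}(s)\big)\chi_0(s)\,\ud s .
\]

\begin{corollary}
If $1<q<\infty$ and $\alpha<\acr(q')$, then $\mathcal A$ maps $L^q(\R^{m+1})$ to $L^q_{\alpha,\mathrm{loc}}(\R^n)$.
\end{corollary}

Indeed, the function $G(P,s):=g(s,P(s),\dots,P^{(m-1)}(s))$ is constant along the osculating $k$-planes of the curve with $\gamma'(s)=(\,\cdot-s)^{n-1}$. Take $\chi(u,s)=\chi_1(u)\chi_0(s)$ with $\int\chi_1=1$. On any given ball, $\mathcal Ag$ agrees with $\cR^*(\mathbf 1_BG)$ for some larger ball $B$, and one applies the dual of \eqref{dyadic}.\medskip

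\noindent\emph{Restricted projections.} Let $\pi_s$ be the orthogonal projection onto $V(s)^\perp$. Gan, Guo and Wang \cite{GGW} proved a Marstrand theorem for this family. The estimate \eqref{dyadic} quantifies the regularity of the projected measures.

\begin{corollary}
Let $\mu$ be a compactly supported measure on $\R^n$ with $\mu(B(x,\rho))\le\rho^a$ for all balls. If $0\le\beta<\acr(p)-(n-a)/p'$, then $(\pi_s)_\#\mu$ has a density in $L^p_\beta$ for almost every $s$. In particular, if $a>m$, this applies with $p'=q_{\mathrm{cr}}$ and any $0\le\beta<(a-m)/q_{\mathrm{cr}}$.
\end{corollary}

This follows from \eqref{dyadic} and the bound $\|P_\lambda\mu\|_p\lesssim\lambda^{(n-a)/p'}$. One only has to note that if $\chi(\,\cdot\,,s)=1$ on a large enough ball, then on a given ball $\cR\mu(\,\cdot\,,s)$ is a non-zero multiple of the pull-back of $(\pi_s)_\#\mu$ under $\pi_s$.

\subsection*{Outline of the paper}
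\begin{itemize}
\item Proposition~\ref{necessity} is proved in \S\ref{sec:nec}.
\item In \S\ref{sec:red} we reduce Theorem~\ref{main theorem} to a band-limited estimate, and state two inequalities for the moment curve.
\item The estimate for the cross terms is established in \S\ref{sec:cross}, and the band-limited estimate in \S\ref{sec:proof}.
\item The two inequalities for the moment curve are proved in \S\ref{sec:moment}.
\item The optimisation problem is treated in Appendix~\ref{sec:opt}.
\end{itemize}

\subsection*{Notational conventions} Constants implicit in $\lesssim$ and $\sim$ may depend on $\gamma$, $\chi$, the exponents and the small parameters $\varepsilon$, $h$, $\eta$, but never on $\lambda$ or $L$. A constant implicit in a term $O(h)$ or $O(\eta)$ in an exponent depends only on $n$ and the Lebesgue exponent. The \emph{spectrum} of a function on $\R^n$ is the support of its Fourier transform. We write $x_+:=\max\{x,0\}$ and
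\[
J^i_s\xi:=\inn{\gamma^{(i)}(s)}{\xi}.
\]
Non-degeneracy gives $|\xi|\sim\max_{1\le i\le n}|J_s^i\xi|$, and Taylor's theorem gives
\begin{equation}\label{Taylor}
J^i_{s_0}\xi=\sum_{i'=i}^n\frac{(s_0-s)^{i'-i}}{(i'-i)!}J^{i'}_s\xi+O\big(|s-s_0|^{n+1-i}|\xi|\big),\qquad1\le i\le n.
\end{equation}

\section{Necessary conditions}\label{sec:nec}

\subsection{The adjoint operator} Let $q:=p'$. With the Fourier transform taken in $x$, the adjoint of $\cR$ is given by
\begin{equation}\label{adjoint}
(\cR^*g)\,\widehat{}\,(\xi)=\int M(J^1_s\xi,\dots,J^k_s\xi;s)\,\hat g(\xi,s)\,\ud s,\qquad M(y;s):=\int_{\R^k}e^{-i\inn uy}\chi(u,s)\,\ud u.
\end{equation}
Suppose that \eqref{main ineq} holds for some $\alpha\ge0$. The projection $P_\lambda$ commutes with $\cR$ and maps $L^p_\alpha(\R^{n+1})$ to $L^p(\R^{n+1})$ with norm $O(\lambda^{-\alpha})$. By duality,
\begin{equation}\label{tested}
\|\cR^*g\|_{L^q(\R^n)}\lesssim\lambda^{-\alpha}\|g\|_{L^q(\R^{n+1})}\quad\text{whenever each $g(\,\cdot\,,s)$ has spectrum in $|\xi|\sim\lambda$.}
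\end{equation}
By the hypothesis on $\chi$, there are $s_0\in(0,1)$ and $c>0$ such that $M_0:=M(0;s_0)>0$ and
\begin{equation}\label{positivity}
|M(y;s)-M_0|\le M_0/10\qquad\text{if }\max_i|y_i|\le c\text{ and }|s-s_0|\le c.
\end{equation}
Proposition~\ref{necessity} is obtained by testing \eqref{tested} on two kinds of function.

\subsection{Concentration constraints} Let $\lambda^{-1/m}\le\delta\le1$, and let $\phi\ge0$ be a non-zero bump function supported in $[-1,1]$. Define
\[
\hat g(\xi,s):=\mathbf 1_{[s_0,s_0+c\delta]}(s)\,\phi\Big(\frac{J^n_s\xi}{\lambda}-2\Big)\prod_{i\le k}\phi\Big(\frac{J^i_s\xi}{c}\Big)\prod_{k<i<n}\phi\Big(\frac{J^i_s\xi}{\lambda\delta^{n-i}}\Big),
\]
and put $v:=\prod_{k<i\le n}\lambda\delta^{n-i}$. Then $\|g\|_q\sim\delta^{1/q}v^{1/p}$, while $|\cR^*g(0)|\gtrsim\delta v$ by \eqref{positivity}. By \eqref{Taylor}, the spectrum of $\cR^*g$ lies in the box where $|J^i_{s_0}\xi|\lesssim1+\lambda\delta^{n-i}$ for all $i$. Bernstein's inequality therefore shows that
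\[
\frac{\|\cR^*g\|_q}{\|g\|_q}\gtrsim\delta^{1/p}\prod_{i\le k}(1+\lambda\delta^{n-i})^{-1/q}.
\]
Taking $\delta=1$ gives $\alpha\le k/q$. If $\delta=\lambda^{-1/(m+i)}$ with $0\le i<k$, the right-hand side is comparable to $\delta^{1/p+K_i/q}$, and so $\alpha\le\frac1{m+i}(\frac1p+\frac{K_i}q)$.

\subsection{Cancellation constraint} The bound $\alpha\le1/(2m)$ comes from a randomised example of the type introduced by Wolff \cite{Wolff}. Let $\beta:=c_1\lambda^{-1/m}$ with $c_1$ small, and take $\sim\beta^{-1}$ disjoint intervals $\theta\subsete[s_0,s_0+c]$ of length $\beta$. Choose $s_\theta\in\theta$, and define $\xi_\theta$ by $J^n_{s_\theta}\xi_\theta=\lambda$ and $J^i_{s_\theta}\xi_\theta=0$ for $i<n$. By \eqref{Taylor}, $|J^i_s\xi_\theta|\le c/2$ for $s\in\theta$ and $i\le k$. Let $\hat\psi\ge0$ be a non-zero bump function supported in a small ball about the origin, and set
\[
g(x,s):=\sum_\theta\pm\mathbf 1_\theta(s)e^{i\inn x{\xi_\theta}}\psi(x).
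\]
Then $\|g\|_q\lesssim1$ and $\cR^*g(x)=\sum_\theta\pm e^{i\inn x{\xi_\theta}}\psi_\theta(x)$, where $|\psi_\theta|\gtrsim\beta$ on the unit ball by \eqref{positivity}. Khinchine's inequality provides signs for which $\|\cR^*g\|_q\gtrsim\beta^{1/2}$. This completes the proof of Proposition~\ref{necessity}.

\section{Initial reductions and auxiliary results}\label{sec:red}

\subsection{A band-limited estimate} For $1<q<\infty$ let
\[
\kappa(q):=q\,\acr(q')=\min\Big\{\frac q{2m},\ k,\ \min_{0\le i<k}\frac{q-1+K_i}{m+i}\Big\}.
\]

\begin{theorem}\label{band theorem}
Let $2\le q<\infty$, $\lambda\ge1$ and $\varepsilon>0$. Suppose that for each $s\in[0,1]$ the function $g(\,\cdot\,,s)$ has spectrum in
\[
\{\xi:\lambda/2\le|\xi|\le2\lambda,\ |J^i_s\xi|\le1\text{ for }1\le i\le k\}.
\]
Then
\[
\Big\|\int_0^1g(\,\cdot\,,s)\,\ud s\Big\|_q^q\lesssim_\varepsilon\lambda^{-\kappa(q)+\varepsilon}\int_0^1\|g(\,\cdot\,,s)\|_q^q\,\ud s.
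\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main theorem}, assuming Theorem~\ref{band theorem}]
Decompose the symbol in \eqref{adjoint} dyadically as $M=\sum_{l\ge0}M_l$, with $M_l$ supported in $|y|\le2^l$. The multiplier $M_l(J^1_s\xi,\dots,J^k_s\xi;s)$ is the Fourier transform of a measure on $V(s)$ whose mass is $O_N(2^{-lN})$ for every $N$. If $2^l\le\lambda$, we dilate and apply Theorem~\ref{band theorem} at frequency $2^{-l}\lambda$. For the remaining $l$ we use Minkowski's inequality. Summing in $l$ shows that $P_\lambda\cR^*$ has norm $O(\lambda^{-\kappa(q)/q+\varepsilon})$ on $L^q$ for $q\ge2$, which is \eqref{dyadic} for $p\le2$. For $p>2$ we have $\acr(p)=1/(mp)$, and \eqref{dyadic} follows by interpolating between $p=2$ and the trivial bound at $p=\infty$.

A first order derivative of $\cR P_\lambda f$ in $(x,s)$ is a finite sum of operators of the form \eqref{operator}, applied to $P_\lambda f$ or to its first derivatives. Hence $\|\cR P_\lambda f\|_{L^p_1}\lesssim\lambda^{1-\acr(p)+\varepsilon}\|f\|_p$. Interpolate this with \eqref{dyadic} and sum over dyadic $\lambda$. The frequencies $|\xi|\lesssim1$ are handled trivially.
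\end{proof}

\subsection{Two inequalities for the moment curve}\label{sec:two}
Let $1\le d<n$ and $\gamma_\circ(\sigma):=(\sigma,\sigma^2/2!,\dots,\sigma^d/d!)$. Let $L$ be a power of $2$, and let $\theta$ run over the partition of $[0,1]$ into $L$ equal intervals. Given a surjective linear map $\Lambda\colon\R^n\to\R^d$, a family $(F_\theta)$ of band-limited functions on $\R^n$ is \emph{$\Lambda$-adapted} if $\Lambda$ maps the spectrum of each $F_\theta$ into the $L^{-d}$-neighbourhood of $\gamma_\circ(\theta)$. Define
\[
\nu_d(q):=\min\big\{(q-K_d-1)_+,\ (q/2-d)_+\big\}.
\]

\begin{proposition}\label{square prop}
If $(F_\theta)$ is $\Lambda$-adapted and $2\le q<\infty$, then
\[
\Big\|\sum_\theta F_\theta\Big\|_q^q\lesssim_\varepsilon L^{\nu_d(q)+\varepsilon}\sup_{z_\theta\in\R^n}\int_{\R^n}\Big(\sum_\theta|F_\theta(x-z_\theta)|^2\Big)^{q/2}\ud x.
\]
\end{proposition}

\begin{proposition}\label{weighted prop}
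Let $1\le r<\infty$ and $Q:=r+n^2$. Suppose that $(F_\theta)$ is $\Lambda$-adapted, and that the positive weights $w_\theta$ satisfy
\begin{equation}\label{temperate}
w_\theta(x+\Lambda^\top z)\le(1+L^{-d}|z|)^{2n}w_\theta(x)\qquad\text{for }x\in\R^n,\ z\in\R^d.
\end{equation}
Then
\begin{equation}\label{weighted}
\int_{\R^n}\Big|\sum_\theta F_\theta\Big|^Q\Big(\sum_\theta w_\theta\Big)^{r-Q}\lesssim_\varepsilon L^{(r-1-K_d)_++\varepsilon}\sum_\theta\int_{\R^n}|F_\theta|^Qw_\theta^{r-Q}.
\end{equation}
With $d=0$, the inequality \eqref{weighted} holds for any $L$ functions and any positive weights.
\end{proposition}

In both statements the constants are independent of $\Lambda$. The proofs are deferred to \S\ref{sec:moment}.

\subsection{Boxes and cylinders}\label{sec:boxes} From now on $\lambda$ is large in terms of all other parameters. Given $a\in\R^n$ and $b\in(0,\infty)^n$, consider the boxes
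\begin{equation}\label{box}
\Pi(s):=\{\xi:|J^i_s\xi-a_i|\le b_i\text{ for }1\le i\le n\},\qquad s\in[0,1].
\end{equation}
Put $x_i:=\log_\lambda\max\{|a_i|,b_i\}$ for $i\le n$ and $x_{n+1}:=\max_{i\le n}x_i$. At the scale $\lambda^{-t}$, the size of the $i$th Taylor term is recorded by the line
\[
\ell_i(t):=x_i-it,\qquad1\le i\le n+1.
\]

\begin{definition}
A \emph{crossing} is a value of $t$ at which two of the lines $\ell_i$ meet. Given $h>0$, a number $t$ is \emph{$h$-regular} if its distance to every crossing is at least $2nh$. An index $i\le n$ is \emph{$h$-sharp} if $b_i\le\lambda^{-2nh}|a_i|$.
\end{definition}

There are at most $(n+1)^2$ crossings. Away from them the boxes lie near a cylinder over a moment curve.

\begin{lemma}\label{cylinder}
Let $t\ge0$ be $h$-regular, let $j$ be $h$-sharp and let $1\le d<j$. Suppose that
\begin{equation}\label{dominance}
\ell_i(t)\le\ell_j(t)+2h\qquad\text{for }j-d\le i\le n+1.
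\end{equation}
Let $\delta:=\lambda^{-t}$ and $[s_0,s_0+\delta]\subsete[0,1]$, and define $\Lambda\xi:=\big((-\delta)^{-i}a_j^{-1}J^{j-i}_{s_0}\xi\big)_{i=1}^d$. Then
\[
|\Lambda\xi-\gamma_\circ(\sigma)|\lesssim\lambda^{-2nh}\qquad\text{for all $\sigma\in[0,1]$ and $\xi\in\Pi(s_0+\delta\sigma)$.}
\]
\end{lemma}

\begin{proof}
The slopes of the lines are distinct integers, so their values at $t$ are $2nh$-separated. Thus \eqref{dominance} improves to $\lambda^{x_i}\delta^i\le\lambda^{-2nh}|a_j|\delta^j$ for $i\ne j$. Expand $J^{j-i}_{s_0}\xi$ about $s=s_0+\delta\sigma$ using \eqref{Taylor}. Since $j$ is sharp, the term of index $j$ equals $a_j(-\delta\sigma)^i/i!+O(\lambda^{-2nh}|a_j|\delta^i)$. Each of the other terms, and the remainder, is $O(\lambda^{-2nh}|a_j|\delta^i)$.
\end{proof}

Sharp indices are produced as follows. Given $A\ge\lambda^{-1}$, there is a partition of unity on $[-\lambda^3,\lambda^3]$ consisting of $O(\lambda^{2nh}\log\lambda)$ normalised bump functions. One of them is adapted to $[-A,A]$, and each of the others is adapted to an interval $[a-b,a+b]$ with $|a|\ge A/2$ and $b=\lambda^{-2nh}|a|$. We call this the \emph{$(h,A)$-partition}. Composing one of these bump functions with a linear form gives a Fourier multiplier of norm $O(1)$ on every $L^q$.

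\section{An estimate for cross terms}\label{sec:cross}

Let $\eta>0$ be small and suppose that $\lambda^\eta$ is a power of $2$. A \emph{level} is a non-negative integer multiple of $\eta$. For a level $t$, let $\cT(t)$ be the partition of $[0,1]$ into intervals of length $\lambda^{-t}$. The left endpoint of an interval $\tau$ is denoted by $s_\tau$.

\begin{proposition}\label{cross prop}
Let $0<u<t\le2$ be levels, $1\le r<\infty$, $1\le j\le n$ and $y\ge0$. Let $\tau$ range over the members of $\cT(t)$ contained in a fixed member of $\cT(u)$. Suppose that $|G_\tau|\le H_\tau$, and that every $\zeta$ in the spectrum of $G_\tau$ satisfies
\begin{equation}\label{cross support}
|\zeta|\le\lambda^2,\qquad|J^j_{s_\tau}\zeta|\ge\tfrac12\lambda^{y-\eta},\qquad|J^i_{s_\tau}\zeta|\lesssim\lambda^{(y-(j-i)t)_+}\quad\text{for }i<j.
\end{equation}
Set $d'(v):=\min\{j-1,\lfloor y/v\rfloor\}$ and
\[
\mathbf A:=\sup_{z_\tau\in\R^n}\Big\|\sum_\tau H_\tau(\,\cdot-z_\tau)\Big\|_r^r,\qquad
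\mathbf B:=\lambda^{\int_u^t(r-1-K_{d'(v)})_+\ud v}\sum_\tau\|H_\tau\|_r^r.
\]
Then
\[
\Big\|\sum_\tau G_\tau\Big\|_r^r\lesssim\mathbf A+\lambda^{O(\eta)}\mathbf B.
\]
\end{proposition}

It is essential that no power of $\lambda$ multiplies $\mathbf A$. The proof occupies the rest of this section.

\subsection{Fourier localisation} Apply the $(\eta,\lambda^{y-\eta}/4)$-partition to each of the forms $J^i_{s_\tau}\zeta$ with $i\ge j$. For $i<j$, insert a cutoff adapted to $|J^i_{s_\tau}\zeta|\le\lambda^{\eta/2+(y-(j-i)t)_+}$ which equals $1$ on the spectrum of $G_\tau$. This splits $(G_\tau)$ into $\lambda^{O(\eta)}$ families. Fix a non-zero one, say $(G'_\tau)$. Then $G'_\tau$ has spectrum in a box $\Pi(s_\tau)$ of the form \eqref{box}, where $a$ and $b$ do not depend on $\tau$. Moreover:
\begin{enumerate}[i)]
\item the index $j$ is $\eta$-sharp and $x_j\ge y-3\eta/2$;
\item $x_i=\eta/2+(y-(j-i)t)_+$ for $i<j$, and these indices are not sharp;
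\item $x_i\le y+\eta/2$ whenever $i\le n$ is not sharp.
\end{enumerate}
Define the norm $\|x\|_\tau:=\sup\{\inn x\zeta:|J^i_{s_\tau}\zeta|\le b_i\text{ for all }i\}$. Let $\omega_\tau$ be the probability density proportional to $(1+\|x\|_\tau)^{-2n}$, and put $w_\tau:=H_\tau*\omega_\tau$. We discard any $\tau$ with $H_\tau=0$, so that $w_\tau>0$. The convolution kernel taking $G_\tau$ to $G'_\tau$ is $O(\omega_\tau)$, whence
\begin{equation}\label{majorant}
|G'_\tau|\lesssim w_\tau,\qquad\|w_\tau\|_r\le\|H_\tau\|_r,\qquad\Big\|\sum_\tau w_\tau\Big\|_r^r\le\mathbf A.
\end{equation}
For the last bound, write $\sum_\tau w_\tau$ as the expectation of $\sum_\tau H_\tau(\,\cdot-z_\tau)$, where the $z_\tau$ are independent with densities $\omega_\tau$.

\subsection{Iterated decoupling} Let $v\in[u,t)$ be an $\eta$-regular level with $d:=d'(v)\ge1$, and let $j_*\ge j$ maximise $\ell_i(v)$ among the sharp indices. We claim that
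\begin{equation}\label{cross dominance}
\ell_i(v)\le\ell_{j_*}(v)+2\eta\qquad\text{for }j-d\le i\le n+1.
\end{equation}
This is clear if $i$ is sharp, or if $i=n+1$ and the maximum defining $x_{n+1}$ is attained at a sharp index. In every other case $\ell_i(v)\le y-jv+\eta/2$. For $i>j$ this follows from iii). For $j-d\le i<j$ it follows from ii), because $v\le t$ and $(j-i)v\le y$. By i), the right-hand side is at most $\ell_j(v)+2\eta$, which proves the claim.

By \eqref{cross dominance}, Lemma~\ref{cylinder} applies on each member of $\cT(v)$, with the index $j_*$ and with $h=\eta$. Let $L:=\lambda^\eta$, and group the $G'_\tau$ and the $w_\tau$ according to the member of $\cT(v+\eta)$ containing $\tau$. The grouped functions form a $\Lambda$-adapted family. Lemma~\ref{cylinder} also shows that $\Lambda\Pi(s_\tau)$ has diameter at most $L^{-d}$, so $\|\Lambda^\top z\|_\tau\le L^{-d}|z|$. Therefore the $w_\tau$, and their sums, satisfy \eqref{temperate}.

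We may now use \eqref{weighted} to pass from level $v$ to level $v+\eta$, for $v=u,u+\eta,\dots,t-\eta$ in turn. We take $\varepsilon=\eta$, with $d=d'(v)$ at the regular levels and $d=0$ at the $O_n(1)$ others. Since $d'$ is non-increasing, the first two bounds in \eqref{majorant} lead to
\[
\int\Big|\sum_\tau G'_\tau\Big|^Q\Big(\sum_\tau w_\tau\Big)^{r-Q}\lesssim\lambda^{O(\eta)}\mathbf B.
\]
By H\"older's inequality and the third bound in \eqref{majorant},
\[
\Big\|\sum_\tau G'_\tau\Big\|_r^r\lesssim\lambda^{O(\eta)}\mathbf A^{1-r/Q}\mathbf B^{r/Q}.
\]
Summing over the $\lambda^{O(\eta)}$ families gives an estimate of the same form for $\sum_\tau G_\tau$. Finally, $\lambda^{C\eta}\mathbf A^{1-r/Q}\mathbf B^{r/Q}\le\mathbf A+\lambda^{C\eta Q/r}\mathbf B$, and Proposition~\ref{cross prop} follows.\qed

\section{The proof of Theorem~\ref{band theorem}}\label{sec:proof}

\subsection{Preliminaries} Let $h>0$ be small with $1/h\in\N$, and put $\eta:=h^2$. It suffices to prove the estimate with $\lambda^{O(h)}$ in place of $\lambda^\varepsilon$. After changing $\lambda$ by a factor depending only on $h$, we may assume that $\lambda^\eta$ is a power of $2$. Levels and the partitions $\cT(t)$ are as in \S\ref{sec:cross}.

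Apply the $(h,1)$-partition to each form $J^i_s\xi$ with $i>k$. At the cost of a factor $\lambda^{O(h)}$, we may assume that $g(\,\cdot\,,s)$ has spectrum in the box $\Pi(s)$ from \eqref{box} for every $s$, where:
\begin{itemize}
\item $a_i=0$ and $b_i=1$ for $i\le k$, so that $x_i=0$;
\item every index $i\le n$ with $x_i>0$ is $h$-sharp;
\item $1-h\le x_{n+1}\le1+h$.
\end{itemize}
Fix $a$ and $b$, and call any $g$ with these spectra \emph{admissible}. In this section `regular' means $h$-regular for this choice of $a$ and $b$. For an interval $\tau$ write
\[
F_\tau:=\int_\tau g(\,\cdot\,,s)\,\ud s,\qquad\mathcal N(\tau):=|\tau|^{q-1}\int_\tau\|g(\,\cdot\,,s)\|_q^q\,\ud s.
\]
For levels $u\le t$, let $D(u)$ and $E(u,t)$ be the least constants such that
\[
\|F_{\tau_0}\|_q^q\le D(u)\,\mathcal N(\tau_0),\qquad\int\Big(\sum_{\tau\in\cT(t),\,\tau\subseteq\tau_0}|F_\tau|^2\Big)^{q/2}\le E(u,t)\,\mathcal N(\tau_0)
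\]
for all admissible $g$ and all $\tau_0\in\cT(u)$. Our task is to prove that $D(0)\lesssim\lambda^{-\kappa(q)+O(h)}$.

Translating $g(\,\cdot\,,s)$ by a vector depending on $s$ affects neither admissibility nor $\mathcal N$. The inequality defining $E(u,t)$ therefore remains true if the $F_\tau$ are translated independently. H\"older's inequality gives
\begin{equation}\label{trivial}
D(u)\le D(u+\eta)\le1,\qquad E(u,t)\le\lambda^{q\eta/2}E(u,t+\eta),\qquad E(u,t)\le\lambda^{-q(t-u)/2}.
\end{equation}

\subsection{Geometry of the boxes} Define
\begin{equation}\label{Y def}
Y(t):=\max_{k<i\le n}\big(x_i-(i-k)t\big)=\max_{k<i\le n}\ell_i(t)-\ell_k(t).
\end{equation}
This function is piecewise linear with slopes in $\{-1,\dots,-m\}$, and $|Y(0)-1|\le h$. Let $T\le1+h$ be its zero and let $T_*$ be the least level with $T_*\ge T$. Both $0$ and $T$ are crossings.

For $0<v\le t<T$ put
\[
e_t(v):=\#\{1\le i\le k-1:iv<Y(t)\}.
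\]
If $t\in(0,T)$ is not a crossing, let $j(t)$ be the index attaining the maximum in \eqref{Y def}, and set
\[
l(t):=j(t)-k,\qquad d(t):=l(t)+e_t(t).
\]
These integers are constant between consecutive crossings, and $1\le d(t)<j(t)$. As $Y(t)>0$, the index $j(t)$ is sharp. For $0\le i<k$, the inequality $\ell_{k-i}(t)<\ell_{j(t)}(t)$ is equivalent to $it<Y(t)$. It follows that \eqref{dominance} holds with $j=j(t)$ and $d=d(t)$. Thus Lemma~\ref{cylinder} applies at every regular level $t<T_*$; note that any such level lies in $[2nh,T-2nh]$.

\subsection{Passing to a square function}

\begin{lemma}\label{step one}
If $u<T_*$ is a regular level, then $D(u)\lesssim\lambda^{h\nu_{d(u)}(q)+\eta}E(u,u+h)$.
\end{lemma}

\begin{proof}
Let $\tau_0\in\cT(u)$ and $L:=\lambda^h$. By Lemma~\ref{cylinder}, the $F_\tau$ with $\tau\in\cT(u+h)$ and $\tau\subseteq\tau_0$ form a $\Lambda$-adapted family of degree $d(u)$. Apply Proposition~\ref{square prop} with $\varepsilon=h$.
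\end{proof}

\subsection{Refining the square function} For regular levels $u<t<T_*$ define
\[
c(u,t):=\int_u^t\min\Big\{q-1,\ \frac q2+K_{l(t)-1+e_t(v)}\Big\}\,\ud v.
\]

\begin{lemma}\label{step two}
If $u<t<T_*$ are regular levels, then
\[
E(u,t)\lesssim E(u,t+\eta)+\lambda^{-c(u,t)+O(\eta)}D(t+\eta).
\]
\end{lemma}

\begin{proof}
Fix $\tau_0\in\cT(u)$. For each $\tau\in\cT(t)$ inside $\tau_0$, let $\tau'$ and $\tau''$ range over the members of $\cT(t+\eta)$ contained in $\tau$. Set
\[
S_\tau:=\sum_{\tau'}|F_{\tau'}|^2,\qquad G_\tau:=\sum_{\mathrm{dist}(\tau',\tau'')>0}F_{\tau'}\overline{F_{\tau''}}.
\]
Then $G_\tau$ is real-valued, and
\begin{equation}\label{high low}
|F_\tau|^2\le3S_\tau+G_\tau,\qquad|G_\tau|\le H_\tau:=\lambda^\eta S_\tau.
\end{equation}

Write $j:=j(t)$, $l:=l(t)$ and $y:=x_j-t=Y(t)+(l-1)t>0$. A point in the spectrum of $G_\tau$ has the form $\zeta=\xi-\xi'$, where $\xi\in\Pi(s)$ and $\xi'\in\Pi(s')$ for some $s,s'\in\tau$ with $|s-s'|\ge\lambda^{-t-\eta}$. By Lemma~\ref{cylinder}, the first coordinate of $\Lambda\zeta$ has absolute value at least $\lambda^{-\eta}/2$. Equivalently,
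\[
|J^{j-1}_{s_\tau}\zeta|\ge\tfrac12\lambda^{y-\eta}.
\]
Next, $\ell_{i'}(t)\le\ell_j(t)$ for $i'>k$, and $x_{i'}=0$ for $i'\le k$. Hence \eqref{Taylor} gives
\[
|J^i_{s_\tau}\zeta|\lesssim\max_{i\le i'\le n+1}\lambda^{\ell_{i'}(t)+it}\le\lambda^{(y-(j-1-i)t)_+}\qquad\text{for }i<j-1.
\]
So \eqref{cross support} holds with $j-1$ in place of $j$. The corresponding degree satisfies
\[
d'(v)=\min\{j-2,\lfloor y/v\rfloor\}\ge l-1+e_t(v)\qquad\text{for }u\le v\le t,
\]
because $e_t(v)\le k-1$ and $(l-1+e_t(v))v\le(l-1)t+Y(t)=y$.

Apply Proposition~\ref{cross prop} with $r=q/2$, using the majorants $H_\tau$. Its proof bounds $\|\sum_\tau G_\tau\|_r^r$ by $\lambda^{O(\eta)}\mathbf A^{1-r/Q}\mathbf B^{r/Q}$, so the factor $\lambda^{r\eta}$ which $H_\tau=\lambda^\eta S_\tau$ contributes to $\mathbf A$ may be transferred to $\mathbf B$. That is,
\[
\Big\|\sum_\tau G_\tau\Big\|_r^r\lesssim\lambda^{-r\eta}\mathbf A+\lambda^{O(\eta)}\mathbf B.
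\]
By translation invariance, $\lambda^{-r\eta}\mathbf A\le E(u,t+\eta)\mathcal N(\tau_0)$. Furthermore,
\[
\sum_\tau\|H_\tau\|_r^r\le\lambda^{O(\eta)}\sum_{\tau'\subseteq\tau_0}\|F_{\tau'}\|_q^q\le\lambda^{-(q-1)(t-u)+O(\eta)}D(t+\eta)\,\mathcal N(\tau_0).
\]
Since $q-1-(r-1-K)_+=\min\{q-1,q/2+K\}$, we obtain $\mathbf B\le\lambda^{-c(u,t)+O(\eta)}D(t+\eta)\mathcal N(\tau_0)$. The lemma follows on summing the first inequality of \eqref{high low} over $\tau$ and taking $L^r$ norms.
\end{proof}

\subsection{The exponent} Let $\Phi(u,Y):=\sum_{i=0}^{k-1}(Y-iu)_+$, and for $u\ge0$ define
\begin{equation}\label{W def}
W(u):=\min_{A,B\ge0}\Big\{(q-1)A+\frac q2B+\Phi\big(u+A,\,Y(u)-m(A+B)\big)\Big\}.
\end{equation}
The three terms correspond to three possible behaviours of $g$. Over a range of levels of length $A$ it is confined to one interval. Over a further range of length $B$ it exhibits square root cancellation. After that it interferes constructively.

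\begin{lemma}\label{W lemma}
We have $W(0)\ge\kappa(q)-kh$ and $W(T_*)=0$. Moreover, the following hold for $0\le u<t$.
\begin{enumerate}[a)]
\item $W(u)\le(q-1)(t-u)+W(t)$.
\item If $u\le T$, then $W(u)\le\frac q2(T-u)$.
\item If $t<T$ and $[u,t]$ contains no crossing, then $W(u)\le K_{d(u)}(t-u)+W(t)$.
\item If $u$ and $t$ are regular levels with $t<T_*$, then $W(u)\le c(u,t)+W(t)$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{sec:opt}. We also need the identity
\begin{equation}\label{rate}
\min\Big\{q-1,\frac q2+K_{d-1}\Big\}-\nu_d(q)=\min\{q-1,K_d\},\qquad d\ge1.
\end{equation}
To check it, note that $\nu_d(q)=(q-K_d-1)_+$ if $q\le2K_{d-1}+2$, and $\nu_d(q)=q/2-d$ otherwise.

\subsection{Closing the induction} For levels $u\le t$, let $Z(u,t)$ be $\eta$ times the number of levels in $[u,t)$ which are not regular. Then $Z(0,T_*)=O(h)$. On the other hand,
\begin{equation}\label{Z lower}
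Z(u,t)\ge h\qquad\text{if $u$ is regular and $(u,t]$ contains a crossing.}
\end{equation}
We show by downward induction on the level $u\le T_*$ that
\begin{equation}\label{induction}
D(u)\lesssim\lambda^{-W(u)+C_1h(T_*-u)+C_1Z(u,T_*)},
\end{equation}
where $C_1$ depends only on $n$ and $q$. There are at most $2/\eta$ levels, so the implicit constant may grow at each step. By Lemma~\ref{W lemma}, the case $u=0$ completes the proof of Theorem~\ref{band theorem}.

For $u=T_*$, \eqref{induction} is the bound $D(T_*)\le1$. If $u<T_*$ is not regular, it follows from $D(u)\le D(u+\eta)$ and Lemma~\ref{W lemma} a), provided $C_1\ge q$.

Now suppose that $u<T_*$ is regular. Write $d:=d(u)$ and $\nu:=\nu_d(q)\le q/2$. Begin with Lemma~\ref{step one}, and then increase the second argument of $E$ from $u+h$ to $T_*$. Use Lemma~\ref{step two} at the regular levels and the second bound in \eqref{trivial} at the others, and finish with the third bound in \eqref{trivial}. The outcome is
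\begin{equation}\label{recursion}
D(u)\lesssim\lambda^{h\nu+O(\eta)}\Big(\lambda^{-q(T-u)/2+qZ(u,T_*)}+\max_t\lambda^{-c(u,t)+qZ(u,t)}D(t+\eta)\Big),
\end{equation}
where $t$ ranges over the regular levels in $[u+h,T_*)$.

The first term in \eqref{recursion} is acceptable by Lemma~\ref{W lemma} b) and \eqref{Z lower}, since $T$ is a crossing. For the second, we claim that
\begin{equation}\label{Bellman}
W(u)\le c(u,t)-h\nu+qZ(u,t)+W(t).
\end{equation}
If $[u,t]$ contains a crossing, this is a consequence of Lemma~\ref{W lemma} d) and \eqref{Z lower}. If it does not, then $l(t)-1+e_t(v)\ge d-1$ for $v\in[u,t]$. As $t-u\ge h$, the identity \eqref{rate} yields
\[
c(u,t)-h\nu\ge(t-u)\min\{q-1,K_d\},
\]
and \eqref{Bellman} follows from parts a) and c) of Lemma~\ref{W lemma}.

Combine \eqref{Bellman} with the induction hypothesis for $D(t+\eta)$ and the bound $W(t)\le W(t+\eta)+q\eta$. The contribution of $t$ to \eqref{recursion} is then at most a constant multiple of
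\[
\lambda^{-W(u)+O(\eta)+2qZ(u,t)+C_1h(T_*-t)+C_1Z(t,T_*)}.
\]
Since $h(t-u)\ge h^2=\eta$, this gives \eqref{induction} once $C_1$ is large enough.\qed

\section{Proof of the inequalities for the moment curve}\label{sec:moment}

\subsection{Decoupling and square function estimates} We keep the notation of \S\ref{sec:two}. For $\theta=[\sigma_\theta,\sigma_\theta+L^{-1}]$ define the slab
\[
\Sigma_\theta:=\Big\{\gamma_\circ(\sigma_\theta)+\sum_{i=1}^dt_iL^{-i}\gamma_\circ^{(i)}(\sigma_\theta):|t_i|\le C_d\Big\}\subseteq\R^d.
\]
The constant $C_d$ is chosen so that the concentric slab of half the size contains the $2L^{-d}$-neighbourhood of $\gamma_\circ(\theta)$. Let $\phi_\theta$ be a normalised bump function adapted to $\Sigma_\theta$ which equals $1$ on the smaller slab.

\begin{theorem}\label{black box}
Suppose that $f_\theta\colon\R^d\to\mathbb C$ has spectrum in $\Sigma_\theta$ for each $\theta$, and let $\varepsilon>0$.
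\begin{enumerate}[a)]
\item \emph{(Bourgain--Demeter--Guth \cite{BDG}.)} For $q=d(d+1)$,
\[
\Big\|\sum_\theta f_\theta\Big\|_q\lesssim_\varepsilon L^\varepsilon\Big(\sum_\theta\|f_\theta\|_q^2\Big)^{1/2}.
\]
\item \emph{(Guth--Maldague \cite{GM}.)} For $2\le q\le(d^2+d+2)/2$,
\[
\Big\|\sum_\theta f_\theta\Big\|_q\lesssim_\varepsilon L^\varepsilon\Big\|\Big(\sum_\theta|f_\theta|^2\Big)^{1/2}\Big\|_q.
\]
\end{enumerate}
\end{theorem}

For $d=1$ both parts are Plancherel's theorem. Part b) is the classical C\'ordoba--Fefferman inequality when $d=2$, and is due to Maldague \cite{Mal} when $d=3$.

If $(F_\theta)$ is $\Lambda$-adapted, then for each $x$ the function $z\mapsto F_\theta(x+\Lambda^\top z)$ has spectrum in the $L^{-d}$-neighbourhood of $\gamma_\circ(\theta)$. By Fubini's theorem, any inequality between integrals that is valid for such functions on $\R^d$ transfers to $\R^n$.

\subsection{Proof of Proposition~\ref{weighted prop}} Define $\varsigma$ and $\varrho$ by $Q/\varsigma=Q-K_d$ and $Q/\varrho=Q-r+1$. For numbers $b_\theta\ge0$ and $w_\theta>0$, two applications of H\"older's inequality give
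\begin{equation}\label{Holder}
\|b\|_{\ell^\varsigma}^Q\le L^{(r-1-K_d)_+}\|b\|_{\ell^\varrho}^Q\le L^{(r-1-K_d)_+}\Big(\sum_\theta w_\theta\Big)^{Q-r}\sum_\theta b_\theta^Qw_\theta^{r-Q}.
\end{equation}
If $d=0$, then $\varsigma=1$, and \eqref{weighted} follows by applying \eqref{Holder} pointwise.

Let $d\ge1$. We may work on $\R^d$ with $\Lambda$ equal to the identity. Tile $\R^d$ by cubes $B$ with side $L^d$ and centre $z_B$. Let $\psi_B$ be a translate and dilate of a fixed Schwartz function, with $|\psi_B|\ge1$ on $B$ and spectrum in $B(0,L^{-d})$. Interpolate Theorem~\ref{black box} a) with the trivial $\ell^1(L^\infty)\to L^\infty$ bound for the operator $(f_\theta)\mapsto\sum_\theta\phi_\theta(D)f_\theta$. Since $Q\ge2K_d$, this gives
\[
\Big\|\sum_\theta F_\theta\Big\|_{L^Q(B)}\lesssim L^{\varepsilon/Q}\Big(\sum_\theta\|\psi_BF_\theta\|_Q^\varsigma\Big)^{1/\varsigma}.
\]
Apply \eqref{Holder} with the weights $w_\theta(z_B)$. By \eqref{temperate}, each $w_\theta$ is comparable to $w_\theta(z_B)$ on $B$, and
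\[
\sum_B|\psi_B(z)|^Qw_\theta(z_B)^{r-Q}\lesssim w_\theta(z)^{r-Q}.
\]
Summation over $B$ now yields \eqref{weighted}.\qed

\subsection{Proof of Proposition~\ref{square prop}} Let $q_0:=K_d+1$, so that $q_0\ge2d$. For $q\le q_0$ the proposition is contained in Theorem~\ref{black box} b). For $q>q_0$ we prove the estimate with each of the exponents $q-q_0$ and $q/2-d$. Denote the supremum in the statement by $\mathbf S$.\medskip

\noindent\emph{The exponent $q-q_0$.} Let $P_\theta$ be the multiplier operator with symbol $\phi_\theta\circ\Lambda$. It fixes $F_\theta$, and it is given by convolution with a measure of mass $O(1)$. Consider the analytic family
\[
U_z:=\sum_\theta P_\theta\big(|F_\theta|^{zq/q_0}\operatorname{sgn}F_\theta\big),\qquad0\le\operatorname{Re}z\le1.
\]
For $\operatorname{Re}z=0$ we have $\|U_z\|_\infty\lesssim L$. For $\operatorname{Re}z=1$, apply Theorem~\ref{black box} b), and then dominate the $P_\theta$ by averages of independent translations. Since $q\ge q_0$, we obtain
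\[
\|U_z\|_{q_0}^{q_0}\lesssim L^\varepsilon\sup_{z_\theta}\int\Big(\sum_\theta|F_\theta(x-z_\theta)|^{2q/q_0}\Big)^{q_0/2}\ud x\le L^\varepsilon\mathbf S.
\]
At $z=q_0/q$ we have $U_z=\sum_\theta F_\theta$, and the three lines lemma gives $\|\sum_\theta F_\theta\|_q^q\lesssim L^{q-q_0+\varepsilon}\mathbf S$.\medskip

\noindent\emph{The exponent $q/2-d$.} We use the broad-narrow argument of Bourgain and Guth \cite{BG}. Let $\mathfrak B(L)$ be the least constant such that
\[
\int_{\R^d}\Big|\sum_\theta f_\theta\Big|^q\le\mathfrak B(L)\int_{\R^d}S^q,\qquad S:=\Big(\sum_\theta|f_\theta|^2\Big)^{1/2},
\]
whenever each $f_\theta$ has spectrum in $\Sigma_\theta$. Let $N\le L$ be a power of $2$. Divide $[0,1]$ into $N$ equal intervals $\tau$ and put $f_\tau:=\sum_{\theta\subseteq\tau}f_\theta$. At each point, either at most $2d-2$ of the $|f_\tau|$ are at least $N^{-1}\max_\tau|f_\tau|$, or $d$ pairwise non-adjacent intervals have this property. Consequently
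\begin{equation}\label{broad narrow}
\Big|\sum_\theta f_\theta\Big|\le2d\max_\tau|f_\tau|+N^2\max_{\tau_1,\dots,\tau_d}\prod_{i=1}^d|f_{\tau_i}|^{1/d},
\end{equation}
where the second maximum is over distinct, pairwise non-adjacent intervals. By the affine symmetries of the moment curve, $\sum_\tau\|f_\tau\|_q^q\le\mathfrak B(L/N)\int S^q$.

To treat the second term, tile $\R^d$ by cubes $B$ of side $L$. Take $\psi_B$ as before, but now with spectrum in $B(0,L^{-1})$. The map $(\sigma_1,\dots,\sigma_d)\mapsto\sum_i\gamma_\circ(\sigma_i)$ is bi-Lipschitz on $\tau_1\times\dots\times\tau_d$: it is injective by Newton's identities, and its Jacobian is a non-zero multiple of a Vandermonde determinant. Hence the spectra of the products $\prod_i\psi_Bf_{\theta_i}$, with $\theta_i\subseteq\tau_i$, have overlap $O_N(1)$. Plancherel's theorem and the bound $|f_\tau|\le L^{1/2}S$ give
\[
\int_B\prod_{i=1}^d|f_{\tau_i}|^{q/d}\lesssim_NL^{q/2-d}\,\sup_BS^{q-2d}\int(|\psi_B|S)^{2d}.
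\]
The spectrum of $S^2$ lies in a ball of radius $O(L^{-1})$. The right-hand side is therefore
\[
\lesssim_NL^{q/2-d}\int S(z)^q\big(1+L^{-1}\mathrm{dist}(z,B)\big)^{-2d}\,\ud z.
\]
Summing over $B$ and returning to \eqref{broad narrow}, we find that
\[
\mathfrak B(L)\le C\,\mathfrak B(L/N)+C_NL^{q/2-d},
\]
with $C$ independent of $N$. Choose $N$ with $N^\varepsilon\ge2C$ and iterate. This gives $\mathfrak B(L)\lesssim_\varepsilon L^{q/2-d+\varepsilon}$, and Fubini's theorem completes the proof.\qed

\appendix

\section{The optimisation problem}\label{sec:opt}

\begin{proof}[Proof of Lemma~\ref{W lemma}]
As $Y(T_*)\le0$, the choice $A=B=0$ in \eqref{W def} shows that $W(T_*)=0$.

Replacing $Y(0)$ by $1$ changes $W(0)$ by at most $kh$. The function to be minimised is then piecewise linear on the quadrant $A,B\ge0$. It breaks along the lines $(m+i)A+mB=1$ for $0\le i<k$, all of which pass through $(0,1/m)$. The minimum is attained at a vertex of this subdivision. At the vertices $(0,0)$, $(0,1/m)$ and $(1/(m+i),0)$ the values are $k$, $q/(2m)$ and $(q-1+K_i)/(m+i)$, respectively. Their minimum is $\kappa(q)$.

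For the remaining claims, let $(A,B)$ attain the minimum defining $W(t)$. We use that $\Phi$ is non-decreasing in its second argument and that $Y(u)-m(t-u)\le Y(t)$.\smallskip

\noindent a) Test the definition of $W(u)$ with the pair $(A+t-u,B)$.\smallskip

\noindent b) Test it with the pair $(0,T-u)$.\smallskip

\noindent c) Test it with $(A,B)$. Here $Y(u)-Y(t)=l(u)(t-u)$. On passing from $t$ to $u$, the $i$th term of $\Phi$ therefore increases by at most $(l(u)+i)(t-u)$. This term vanishes unless $iu<Y(u)$, that is, unless $i\le e_u(u)$. It remains to note that
\[
\sum_{i=0}^{e_u(u)}(l(u)+i)\le K_{d(u)}.
\]

\noindent d) Since $l(t)\ge1$, the integrand defining $c(u,t)$ is at least $\min\{q-1,q/2+K_{e_t(v)}\}$. The function $e_t$ is non-increasing. Hence there is some $u_1\in[u,t]$ such that this minimum equals $q-1$ on $(u,u_1)$ and $q/2+K_{e_t(v)}$ on $(u_1,t)$. Test the definition of $W(u_1)$ with $(A,B+t-u_1)$. Writing $Y':=Y(t)-m(A+B)$, we get
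\[
W(u_1)-W(t)\le\frac q2(t-u_1)+\Phi(u_1+A,Y')-\Phi(t+A,Y').
\]
Finally,
\[
\Phi(u_1+A,Y')-\Phi(t+A,Y')=\int_{u_1}^t\ \sum_{\substack{1\le i<k\\ i(v+A)<Y'}}i\ \ud v\le\int_{u_1}^tK_{e_t(v)}\,\ud v.
\]
Together with part a) on $[u,u_1]$, this proves d).
\end{proof}

\end{document}
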